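\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title[Squares of ellipsephic integers]{Sums of squares of ellipsephic integers:\\ the critical number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Waring's problem, Hardy--Littlewood method, missing digits, self-similar measures}

\begin{document}

\begin{abstract}
We consider sums of $s$ squares of integers whose digits in base $b$ are less than $L$. These sums have density zero when $L<b^{2/s}$, and we prove that they have positive lower density when $L>3b^{2/s}$. When $L>3b^{4/s}$, we obtain the Hardy--Littlewood formula for a weighted count of representations of every integer. Both results rest on a bilinear mean value estimate which is sharp for every base, every digit set and every exponent.
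\end{abstract}
\maketitle

\section{Introduction}

Waring's problem for squares concerns the solubility of the equation
\begin{equation}\label{waring}
N=x_1^2+\dots+x_s^2.
\end{equation}
Here we restrict the digits of the variables, and ask how severe the restriction may be for a given value of $s$. Fix a base $b\geq2$ and a set $\mathcal{D}\subseteq\{0,\dots,b-1\}$ of at least two digits. The associated \emph{ellipsephic} set is
\[
\mathcal{E}=\Big\{\sum_{0\leq i<n}a_ib^i \Bigm| n\geq1,\ a_i\in\mathcal{D}\Big\}.
\]
Let $N_s(Z)$ be the number of integers $N\leq Z$ for which \eqref{waring} is soluble in $\mathcal{E}$. There are $O(X^{\log\#\mathcal{D}/\log b})$ elements of $\mathcal{E}$ up to $X$, so
\begin{equation}\label{necessary}
N_s(Z)=o(Z)\quad\text{whenever}\quad \#\mathcal{D}<b^{2/s}.
\end{equation}
For consecutive digits, we show that this threshold is correct to within a factor of $3$.

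\begin{theorem}\label{basic}
Let $\mathcal{D}=\{0,1,\dots,L-1\}$, where $3b^{2/s}<L\leq b$. Then $N_s(Z)\gg Z$.
\end{theorem}

For example, in base $1000$ the sums of three squares have positive lower density if the digits $0,\dots,300$ are allowed, and density zero if only $0,\dots,98$ are allowed.

The problem of representing integers by squares of ellipsephic numbers was raised by Biggs \cite{Biggs}, who adapted efficient congruencing to these sets. She worked in a prime base, with digit sets for which integers have few representations as sums of $t$ digits. In the most favourable case, where $\mathcal{E}$ also has dimension $1/t$, she proved that $N_s(Z)\gg Z^{1-\epsilon}$ for $s\geq3t$. The condition suggested by \eqref{necessary} is $s>2t$. Her mean value theorem was extended to fractal subsets of the parabola by Chang, de Dios Pont, Greenfeld, Jamneshan, Li and Madrid \cite{Chang}, and Demeter and Fu \cite{DF} have recently obtained further decoupling estimates for regular Cantor sets.

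Biggs and Brandes \cite{BB} treated Waring's problem with one unrestricted variable. Green \cite{Green} removed that variable, showing that if $\mathcal{D}$ consists of two coprime digits, then every large integer is a sum of at most $b^{160k^2}$ $k$th powers of elements of $\mathcal{E}$. The number of summands in such a statement must grow like a power of $b$. Indeed, with digits less than $L$, the integer $b^{2n}-1$ requires at least $(b-1)^2/(L-1)^2$ squares. With fewer variables, the appropriate goals are positive density and an asymptotic formula which accounts for the local obstructions.

Our main tool is a mean value estimate valid for all digit sets. Let $A\subseteq\{0,\dots,b-1\}$ have $r\geq2$ elements, and put
\[
\alpha=\frac{\log r}{\log b},\qquad \mathcal{A}_n=\Big\{\sum_{0\leq i<n}a_ib^i\Bigm| a_i\in A\Big\},\qquad X=b^n,\qquad Y=r^n.
\]
Writing $e(z)=e^{2\pi iz}$, we define
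\[
P_n(\theta)=Y^{-4}\sum_{x,x',y,y'\in\mathcal{A}_n}e\big(\theta(x-x')(y-y')\big),
\]
which is real and non-negative. Implied constants may depend on the base, the digits, the exponents and any fixed small parameters such as $\epsilon>0$, but not on $n$.

\begin{theorem}\label{mean}
For every real $m>0$, we have
\[
\int_0^1P_n(\theta)^m\,d\theta\ll X^{\epsilon}\big(Y^{-m}+X^{-2}\big).
\]
\end{theorem}

Both terms are necessary, since $P_n(\theta)\geq Y^{-1}$ for all $\theta$, and $P_n(\theta)\gg1$ for $|\theta|\leq(8X^2)^{-1}$. When $m$ is an integer, the theorem determines, to within a factor $X^\epsilon$, the number of ellipsephic solutions of
\[
\sum_{i=1}^m(x_i-x_i')(y_i-y_i')=0.
\]
The divisor bound handles $m\leq2$, whereas the critical exponent is $m=2/\alpha$.

We next describe the consequences for \eqref{waring}. Let $w$ be a probability distribution on the digits $\{0,\dots,b-1\}$, and let $a_0,a_1,\dots$ be independent digits with distribution $w$. They define a random integer, a random real number and a random $b$-adic integer,
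\[
x=\sum_{0\leq i<n}a_ib^i,\qquad \xi=\sum_{i\geq1}a_ib^{-i},\qquad \zeta=\sum_{i\geq0}a_ib^i\in\Z_b=\varprojlim\Z/b^j\Z.
\]
Using subscripts for independent copies, we set
\[
f(\theta)=\E\,e(\theta x^2),\qquad R_s(N)=\PP(x_1^2+\dots+x_s^2=N).
\]
Thus $R_s(N)$ is a weighted count of the solutions of \eqref{waring}. We write $\sigma_p(N)$ for the usual $p$-adic density of solutions of \eqref{waring} in unrestricted variables.

\begin{theorem}\label{circle}
Suppose that either
\begin{enumerate}
\item[(a)] $3\max A<b$, and $w$ is the distribution of the sum of three independent uniform elements of $A$, in which case put $\kappa=4/\alpha$; or
\item[(b)] $w$ is the uniform distribution on $A$, in which case put $\kappa=12/\alpha$.
\end{enumerate}
Then for every real $t>\kappa$ we have
\begin{equation}\label{moment}
\int_0^1|f(\theta)|^t\,d\theta\ll X^{-2}.
\end{equation}
Suppose in addition that $\gcd(A-A)=1$ and $s>\kappa$. Then $\xi_1^2+\dots+\xi_s^2$ has a continuous density $\mathfrak{J}$ on $\R$, and $\zeta_1^2+\dots+\zeta_s^2$ has a continuous density $\mathfrak{B}$ on $\Z_b$. As $n\to\infty$, we have
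\begin{equation}\label{asymp}
X^2R_s(N)=\mathfrak{J}(N/X^2)\,\mathfrak{B}(N)\prod_{p\nmid b}\sigma_p(N)+o(1),
\end{equation}
uniformly in $N$.
\end{theorem}

For $s>\kappa/2$, the formula holds in mean square in a truncated form, which we record in \eqref{meansquare}.

\begin{proof}[Deduction of Theorem \ref{basic}]
Take $A=\{0,\dots,r-1\}$ with $r=\lceil L/3\rceil$. Then $A+A+A\subseteq\mathcal{D}$ and $\alpha>2/s$, so case (a) applies with $t=2s$. By Parseval's identity, $\sum_NR_s(N)^2\ll X^{-2}$. Since $\sum_NR_s(N)=1$, Cauchy's inequality gives $N_s(sX^2)\gg X^2$. This holds for every power $X$ of $b$, and the theorem follows.
\end{proof}

The same argument in case (b) shows that for an arbitrary digit set we have $N_s(Z)\gg Z$ as soon as $s>6\log b/\log\#\mathcal{D}$. By \eqref{necessary}, this number of variables is within a factor of $3$ of the truth. For individual integers, we obtain the following result.

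\begin{corollary}\label{five}
Let $\mathcal{D}=\{0,\dots,L-1\}$, where $3b^{4/s}<L\leq b$, and let $\mathfrak{J}$ and $\mathfrak{B}$ be the densities of case \emph{(a)} with $A=\{0,\dots,\lceil L/3\rceil-1\}$. For each $\delta>0$, every sufficiently large $N$ such that $\mathfrak{J}(N/b^{2n})\mathfrak{B}(N)\geq\delta$ for some $n$ is a sum of $s$ squares of elements of $\mathcal{E}$.
\end{corollary}

\begin{proof}
We have $s>4/\alpha\geq4$. For $s\geq5$ the classical singular series is bounded below \cite[Theorem 4.6]{Vaughan} and each of its factors is bounded above, so $\prod_{p\nmid b}\sigma_p(N)\gg1$. As $\mathfrak{J}$ is supported in $[0,s]$, the hypothesis forces $n$ to be large when $N$ is large. Now apply \eqref{asymp}.
\end{proof}

In particular, five squares suffice when $L>3b^{4/5}$. The exponent $4/s$ is the limit of square-root cancellation. For any weight on $L$ digits we have $\int_0^1|f|^2\geq L^{-n}$, so \eqref{moment} fails for $t=s\geq 2$ when $L<b^{4/s}$.

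Some questions remain open. We do not remove the factor of $3$, and in case (a) the asymptotic formula is for a weighted count. The densities $\mathfrak{J}$ and $\mathfrak{B}$ are positive on dense open subsets of their supports, but we do not determine their zeros. The proof also uses compactness, so it gives no explicit constants.

To prove Theorem \ref{mean}, we let the factors $x-x'$ and $y-y'$ have different lengths, and shorten them in turn. We examine the leading digits of $\lceil1/\alpha\rceil$ copies of the first factor. If these are in general position, a theorem of Shmerkin \cite{Shmerkin} on self-similar measures lets us remove $j$ digits from the second factor and save nearly $b^{-j}$ in the mean value. If they nearly satisfy a linear relation of small height, we remove $j$ digits from both factors and save nearly $r^{-j}$ pointwise. Positivity allows us to discard the digits that have been removed, so the process can be iterated. The two savings balance exactly at $m=2/\alpha$. The dichotomy is modelled on the broad--narrow method of Bourgain and Guth \cite{BG}, and Shmerkin's theorem builds on work of Hochman \cite{Hochman}.

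Section \ref{prelim} sets up the iteration, and Section \ref{pfmean} completes the proof of Theorem \ref{mean}. In Section \ref{pfcircle} we remove the factor $X^\epsilon$ and prove Theorem \ref{circle}.

\section{Preliminaries}\label{prelim}

For $k\geq0$, let $\nu_k$ be the distribution of $u-u'$, where $u$ and $u'$ are independent and uniform on $\mathcal{A}_k$. It is supported in $(-b^k,b^k)$ and gives mass at most $r^{-k}$ to each integer. Its Fourier transform is
\[
\phi_k(\theta)=\E_{h\sim\nu_k}e(\theta h)=\Big|r^{-k}\sum_{u\in\mathcal{A}_k}e(\theta u)\Big|^2\in[0,1].
\]
For $0\leq j\leq k$, a variable with distribution $\nu_k$ may be written as $h'+b^{k-j}h''$, with $h'\sim\nu_{k-j}$ and $h''\sim\nu_j$ independent. Hence
\begin{equation}\label{product}
\phi_k(\theta)=\phi_{k-j}(\theta)\,\phi_j(b^{k-j}\theta).
\end{equation}

We define
\[
P_{k,l}(\theta)=\E_{h\sim\nu_k}\E_{z\sim\nu_l}e(\theta hz)=\E_{h\sim\nu_k}\phi_l(\theta h),
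\]
so that $P_n=P_{n,n}$. This is a trigonometric polynomial of degree less than $b^{k+l}$, with values in $[0,1]$, and it is symmetric in $k$ and $l$. By \eqref{product}, it is non-increasing in each of $k$ and $l$. Keeping the second factor in \eqref{product} instead, we also find that
\begin{equation}\label{top}
P_k(\theta)\leq P_j(b^{2(k-j)}\theta)\qquad(0\leq j\leq k).
\end{equation}
Finally, for every real $\gamma$, the non-negativity of $\phi_k$ gives
\begin{equation}\label{shift}
\E_{h\sim\nu_k}\phi_l(\theta h+\gamma)=\E_{z\sim\nu_l}e(\gamma z)\phi_k(\theta z)\leq P_{k,l}(\theta).
\end{equation}

The first lemma bounds the contribution from values of $h$ in a short interval.

\begin{lemma}\label{interval}
Let $0\leq j\leq\min\{k,l\}$, and let $I$ be an interval of length at most $2b^{k-j}$. Then
\[
\E_{h\sim\nu_k}1_I(h)\phi_l(\theta h)\leq5r^{-j}P_{k-j,l-j}(\theta).
\]
\end{lemma}

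\begin{proof}
Write $h=h'+b^{k-j}h''$ as above. The condition $h\in I$ confines $h''$ to at most five values, each of probability at most $r^{-j}$. For each of them, \eqref{shift} bounds the average of $\phi_l(\theta h)$ over $h'$ by $P_{k-j,l}(\theta)\leq P_{k-j,l-j}(\theta)$.
\end{proof}

The next lemma lets us work with exponents which are not integers. All norms are taken on $\R/\Z$.

\begin{lemma}\label{trig}
Let $G\geq0$ be a trigonometric polynomial of degree less than an integer $D$, and let $m\geq1$.
\begin{enumerate}
\item[(i)] If $\Theta\subset\R/\Z$ is $D^{-1}$-separated, then $\sum_{\theta\in\Theta}G(\theta)^m\ll_mD\|G\|_m^m$.
\item[(ii)] If $0<\rho<m$, there is a trigonometric polynomial $W\geq G^\rho$ of degree less than $D$ with $\|W\|_{m/\rho}\ll_m\|G\|_m^\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq i<D$, let $M_i$ be the maximum of $G$ on $I_i=[i/D,(i+1)/D]$. Then
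\[
M_i^m\leq D\int_{I_i}G^m+m\int_{I_i}G^{m-1}|G'|.
\]
By H\"older's inequality and Bernstein's inequality $\|G'\|_m\leq2\pi D\|G\|_m$, we obtain
\begin{equation}\label{maxsum}
\sum_iM_i^m\leq(1+2\pi m)D\|G\|_m^m,
\end{equation}
which proves (i).

Let $K(\theta)=(\sin\pi D\theta)^2/(D\sin\pi\theta)^2$, and let $K_i$ be its translate to the midpoint of $I_i$. These Fej\'er kernels have degree less than $D$ and integral $1/D$. They satisfy $\sum_iK_i=1$, and $K_i\geq4/\pi^2$ on $I_i$. Thus $W=(\pi^2/4)\sum_iM_i^\rho K_i$ majorises $G^\rho$. Jensen's inequality gives
\[
\Big(\sum_iM_i^\rho K_i\Big)^{m/\rho}\leq\sum_iM_i^mK_i,
\]
and (ii) follows on integrating and using \eqref{maxsum}.
\end{proof}

We require one deep result. It is the case of \cite[Theorem 6.2]{Shmerkin} with $q=2$, uniform weights and contraction ratio $1/b$.

\begin{lemma}[Shmerkin]\label{shm}
Let $\mathcal{T}\subset\R$ be finite, with at least two elements. Let $\mu$ be the distribution of $\sum_{i\geq0}t_ib^{-i}$, where the $t_i$ are independent and uniform on $\mathcal{T}$. Suppose that there is a constant $R>0$ such that, for infinitely many $k$, every non-zero polynomial $F$ of degree at most $k$ with coefficients in $\mathcal{T}-\mathcal{T}$ satisfies $|F(1/b)|\geq b^{-Rk}$. Then
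\[
\liminf_{\ell\to\infty}\frac{-\log\sum_I\mu(I)^2}{\ell\log2}=\min\Big\{1,\frac{\log\#\mathcal{T}}{\log b}\Big\},
\]
where $I$ runs over the dyadic intervals of length $2^{-\ell}$.
\end{lemma}

We now put
\[
m_0=2/\alpha,\qquad d=\lceil1/\alpha\rceil,
\]
and note that $d<m_0$ and $r^d\geq b$. Fix $\eta$ with $0<\eta<\alpha/2$. For $j\geq1$, define
\begin{align*}
U_j&=\big\{\bm{y}\in\R^d\bigm| \PP_{\bm{z}\sim\nu_j^d}\big(|\bm{y}\cdot\bm{z}|\leq d+1\big)<b^{-(1-\eta)j}\big\},\\
V_j&=\big\{\bm{y}\in\R^d\bigm| |\bm{g}\cdot\bm{y}|<b^{-j}\text{ for some }\bm{g}\in\Z^d\text{ with }0<|\bm{g}|_\infty\leq b^{\eta j/d}\big\}.
\end{align*}
These sets describe the two cases of our dichotomy.

\begin{lemma}\label{cover}
For each $j_0\geq1$ there exists $J\geq j_0$ such that
\[
[-1,1]^d\subseteq\bigcup_{j_0\leq j\leq J}(U_j\cup V_j).
\]
\end{lemma}

\begin{proof}
The sets $V_j$ are open. So are the sets $U_j$, because the probability in their definition is a finite non-negative combination of indicator functions of closed sets. By compactness, it suffices to show that if $\bm{y}\in[-1,1]^d$ lies in no $V_j$ with $j\geq j_0$, then $\bm{y}\in U_j$ for all large $j$.

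The coordinates of such a vector $\bm{y}$ are linearly independent over $\mathbb{Q}$. The set $\mathcal{T}=\{\bm{y}\cdot\bm{a}\mid\bm{a}\in A^d\}$ therefore has $r^d\geq b$ elements. If $F$ is a polynomial as in Lemma \ref{shm}, then $b^kF(1/b)=\bm{g}\cdot\bm{y}$, where
\[
\bm{g}=\sum_{i=0}^k(\bm{a}_i-\bm{a}_i')b^{k-i}
\]
with $\bm{a}_i,\bm{a}_i'\in A^d$, and $\bm{a}_i\neq\bm{a}_i'$ for some $i$. Uniqueness of base $b$ expansions gives $0<|\bm{g}|_\infty<b^{k+1}$. Taking $j=\lceil(k+1)d/\eta\rceil$, we see that $|F(1/b)|\geq b^{-k-j}$ for all large $k$. Hence Lemma \ref{shm} applies, and the limit inferior is $1$.

Let $T$ and $T'$ be independent with distribution $\mu$. If $\delta\leq2^{-\ell}$, then $\PP(|T-T'|\leq\delta)\leq3\sum_I\mu(I)^2$. It follows that
\begin{equation}\label{collision}
\PP(|T-T'|\leq\delta)\leq\delta^{1-\eta/2}
\end{equation}
for all sufficiently small $\delta$. Truncating the series for $T$ and $T'$ after $j$ terms changes each by at most $db^{1-j}$. The difference of the truncations has the distribution of $b^{1-j}\bm{y}\cdot\bm{z}$ with $\bm{z}\sim\nu_j^d$. Applying \eqref{collision} with $\delta=(3d+1)b^{1-j}$, we conclude that $\bm{y}\in U_j$ for all large $j$.
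\end{proof}

The last lemma of this section is the step that we iterate.

\begin{lemma}\label{step}
Let $j_0$ and $J$ be as in Lemma \ref{cover}. For $k,l\geq J$, we have
\[
\|P_{k,l}\|_{m_0}\leq C\sum_{j=j_0}^J\Big(b^{-(1-\eta)j/m_0}\|P_{k,l-j}\|_{m_0}+b^{-(\alpha-\eta)j}\|P_{k-j,l-j}\|_{m_0}\Big),
\]
where $C$ depends only on $\alpha$.
\end{lemma}

\begin{proof}
We start from the identity
\begin{equation}\label{expand}
P_{k,l}(\theta)^d=\E_{\bm{h}\sim\nu_k^d}\prod_{i=1}^d\phi_l(\theta h_i),
\end{equation}
in which all terms are non-negative, and apply Lemma \ref{cover} to $b^{-k}\bm{h}$. Let $B_j(\theta)$ denote the contribution from those $\bm{h}$ with $b^{-k}\bm{h}\in U_j$.

Consider the contribution from $V_j$. There are at most $3^db^{\eta j}$ vectors $\bm{g}$ in its definition. Fix one of them, and choose $i$ with $g_i\neq0$. Once the other coordinates of $\bm{h}$ are fixed, the inequality $|\bm{g}\cdot\bm{h}|<b^{k-j}$ confines $h_i$ to an interval of length at most $2b^{k-j}$. Lemma \ref{interval} therefore gives
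\[
P_{k,l}^d\leq\sum_{j=j_0}^JB_j+P_{k,l}^{d-1}E,\qquad\text{where}\quad E=5\cdot3^d\sum_{j=j_0}^Jb^{-(\alpha-\eta)j}P_{k-j,l-j}.
\]
At each $\theta$, either $P_{k,l}\leq2E$ or $P_{k,l}^d\leq2\sum_jB_j$. Consequently
\begin{equation}\label{pointwise}
P_{k,l}\leq2E+2\sum_{j=j_0}^JB_j^{1/d}.
\end{equation}

It remains to bound the norm of $B_j^{1/d}$. Put $D=b^{k+l-j}$, and let $W$ be the majorant of $P_{k,l-j}^{m_0-d}$ supplied by Lemma \ref{trig}(ii) with $m=m_0$. Since $B_j\leq P_{k,l}^d\leq P_{k,l-j}^d$, we have $B_j^{m_0/d}\leq B_jW$. By \eqref{product},
\[
\prod_{i=1}^d\phi_l(\theta h_i)=G_{\bm{h}}(\theta)\,\E_{\bm{z}\sim\nu_j^d}\,e(\theta b^{l-j}\bm{h}\cdot\bm{z}),\qquad G_{\bm{h}}(\theta)=\prod_{i=1}^d\phi_{l-j}(\theta h_i).
\]
The trigonometric polynomial $G_{\bm{h}}W$ is non-negative and has degree less than $(d+1)D$. Its Fourier coefficient at $-b^{l-j}\bm{h}\cdot\bm{z}$ therefore vanishes unless $|b^{-k}\bm{h}\cdot\bm{z}|\leq d+1$, and its modulus never exceeds $\int_0^1G_{\bm{h}}W$. When $b^{-k}\bm{h}\in U_j$, it follows that
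\[
\int_0^1W(\theta)\prod_{i=1}^d\phi_l(\theta h_i)\,d\theta\leq b^{-(1-\eta)j}\int_0^1G_{\bm{h}}W.
\]
We average over $\bm{h}$, dropping the restriction to $U_j$ on the right. As $\E_{\bm{h}}G_{\bm{h}}=P_{k,l-j}^d$, H\"older's inequality yields
\begin{align*}
\int_0^1B_j^{m_0/d}&\leq b^{-(1-\eta)j}\|P_{k,l-j}\|_{m_0}^d\|W\|_{m_0/(m_0-d)}\\
&\ll_{m_0}b^{-(1-\eta)j}\|P_{k,l-j}\|_{m_0}^{m_0}.
\end{align*}
The lemma follows on taking norms in \eqref{pointwise}.
\end{proof}

\section{Proof of Theorem \ref{mean}}\label{pfmean}

The constant $C$ in Lemma \ref{step} is independent of $j_0$, so we may choose $j_0$ such that
\[
2C\sum_{j\geq j_0}b^{-\eta j/2}\leq1.
\]
Let $J$ be given by Lemma \ref{cover}, and put $\gamma=\alpha/2-\eta$. Then
\begin{equation}\label{exponents}
(1-\eta)/m_0\geq\gamma+\eta/2\qquad\text{and}\qquad\alpha-\eta=2\gamma+\eta.
\end{equation}
We claim that
\begin{equation}\label{claim}
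\|P_{k,l}\|_{m_0}\leq b^{3J-\gamma(k+l)}\qquad\text{whenever }k,l\geq0\text{ and }|k-l|\leq J.
\end{equation}

We argue by induction on $k+l$, and by symmetry we may assume that $k\leq l$. If $k<J$, then $k+l\leq3J$, and \eqref{claim} holds because $P_{k,l}\leq1$. Otherwise Lemma \ref{step} applies. Since $0\leq l-k\leq J$ and $1\leq j\leq J$, the inductive hypothesis covers both $(k,l-j)$ and $(k-j,l-j)$. Using \eqref{exponents}, we obtain
\[
\|P_{k,l}\|_{m_0}\leq b^{3J-\gamma(k+l)}\,C\sum_{j=j_0}^J\big(b^{-\eta j/2}+b^{-\eta j}\big)\leq b^{3J-\gamma(k+l)},
\]
which proves the claim.

Taking $k=l=n$ gives $\int_0^1P_n^{m_0}\ll X^{-2+2m_0\eta}$. Since $\eta$ may be arbitrarily small, this proves the theorem for $m=m_0$. For $m>m_0$ we use the bound $P_n\leq1$. For $m<m_0$, H\"older's inequality gives
\[
\int_0^1P_n^m\ll X^{-2m/m_0+\epsilon}=X^\epsilon Y^{-m}.
\]
This completes the proof. \qed

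\section{Proof of Theorem \ref{circle}}\label{pfcircle}

We first remove the factor $X^\epsilon$ from Theorem \ref{mean} when $m>m_0$. For $Q\geq1$, let $\mathfrak{M}(Q)$ be the set of points of $\R/\Z$ of the form
\begin{equation}\label{major}
\theta=a/q+\beta X^{-2},\qquad 1\leq q\leq Q,\quad(a,q)=1,\quad|\beta|\leq Q,
\end{equation}
and let $\mathfrak{m}(Q)$ be its complement. In the next three lemmas we assume that $\gcd(A-A)=1$. The letter $c$ denotes a positive constant, which may vary from one occurrence to the next.

\begin{lemma}\label{flat}
For each $\eta>0$ there is an integer $M\geq1$ such that $\int_0^1\phi_l^M\leq b^{-(1-\eta)l}$ for all $l\geq0$.
\end{lemma}

\begin{proof}
Write $\|\theta\|$ for the distance from $\theta$ to $\Z$. The coprimality hypothesis shows that $\phi_1(\theta)\leq\tau$ whenever $\|\theta\|\geq1/(2b)$, for some $\tau<1$. Since $\phi_l(\theta)=\phi_1(\theta)\phi_{l-1}(b\theta)$, we have
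\[
\int_0^1\phi_l^M=\int_0^1\phi_{l-1}(\theta)^M\,\frac1b\sum_{i=0}^{b-1}\phi_1\Big(\frac{\theta+i}{b}\Big)^Md\theta\leq\frac{1+b\tau^M}{b}\int_0^1\phi_{l-1}^M.
\]
It suffices to take $M$ with $1+b\tau^M\leq b^\eta$.
\end{proof}

Vinogradov's bilinear method now gives a weak form of Weyl's inequality. A related estimate for two digits is \cite[Proposition 2.1]{Green}.

\begin{lemma}\label{weyl}
Let $0<\omega\leq1$. Suppose that $(a,q)=1$, that $|\theta-a/q|\leq q^{-2}$ and that $X^\omega\leq q\leq X^{2-\omega}$. Then $P_n(\theta)\ll X^{-c}$, where $c$ may depend on $\omega$.
\end{lemma}

\begin{proof}
Take $M$ from Lemma \ref{flat} with $\eta=\omega/4$, and let $\pi$ be the $M$-fold convolution of $\nu_n$. It is supported in $(-MX,MX)$, and
\[
\sum_y\pi(y)^2\leq\max_y\pi(y)\leq\int_0^1\phi_n^M\leq X^{\eta-1}.
\]
Two applications of Jensen's inequality give
\[
P_n(\theta)^{M^2}\leq\big(\E_{h\sim\nu_n}\phi_n(\theta h)^M\big)^M=\big(\E_{z\sim\pi}\phi_n(\theta z)\big)^M\leq\sum_{y,z}\pi(y)\pi(z)e(\theta yz).
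\]
By Cauchy's inequality and \cite[Lemma 2.2]{Vaughan}, the square of the last sum is at most
\[
\Big(\sum_y\pi(y)^2\Big)^2\sum_{|u|<2MX}\min\{2MX,\|\theta u\|^{-1}\}\ll X^{2\eta-\omega}\log(2X).
\]
The lemma follows.
\end{proof}

\begin{lemma}\label{prune}
For $m>m_0$ and $Q\geq1$, we have
\[
\int_{\mathfrak{m}(Q)}P_n(\theta)^m\,d\theta\ll(Q^{-c}+X^{-c})X^{-2}.
\]
\end{lemma}

\begin{proof}
Since $m>2$, we may choose $\eta>0$ with $m(1-2\eta)>2$. Take $M$ from Lemma \ref{flat}, and put $k=\lfloor n/4\rfloor$. We may assume that $n$ is large. Fix a positive $\omega\leq1/20$ which is so small that $X^\omega\leq2^k$ and $M(\omega n+1)\leq k$.

By Dirichlet's theorem, every $\theta\in\mathfrak{m}(X^\omega)$ satisfies the hypothesis of Lemma \ref{weyl}. Together with Theorem \ref{mean} at the exponent $m_0$, this gives
\begin{equation}\label{minor}
\int_{\mathfrak{m}(X^\omega)}P_n^m\ll X^{-2-c}.
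\end{equation}

Now let $\theta=a/q+\beta X^{-2}$ lie in $\mathfrak{M}(X^\omega)$. Write $q=q_0q_1$, where $q_0$ divides a power of $b$ and $(q_1,b)=1$. Then $a/q\equiv\lambda+a_1/q_1\pmod1$, where $\lambda$ has denominator $q_0$ and $(a_1,q_1)=1$. As $q_0\leq2^k$, we have $b^k\lambda\in\Z$. We shall show that
\begin{equation}\label{factor}
P_n(\theta)\ll q_1^{2\eta-1}P_k(\lambda)P_k(\beta b^{-2k})+X^{\omega-1/4}.
\end{equation}

Put $\Phi=\sum_{\rho\bmod q_1}\phi_k(\rho/q_1)$ and $l=\lceil\log q_1/\log b\rceil$, so that $Ml\leq k$. Following \cite{CDG} and \cite[Section 4]{EV}, we apply H\"older's inequality to blocks of $l$ digits. Multiplication by $b$ permutes the residues modulo $q_1$, so Lemmas \ref{trig}(i) and \ref{flat} give
\begin{equation}\label{Phi}
\Phi\leq\sum_\rho\prod_{0\leq i<M}\phi_l(b^{il}\rho/q_1)\leq\sum_\rho\phi_l(\rho/q_1)^M\ll b^{\eta l}\ll q_1^\eta.
\end{equation}

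Write $h\sim\nu_n$ as $h=h_1+b^kh_2+b^{2k}h'+b^{n-k}h_3$, where $h_1,h_2,h_3\sim\nu_k$ and $h'\sim\nu_{n-3k}$ are independent. Let $\rho$ be the residue of $a_1h$ modulo $q_1$. By \eqref{product},
\[
\phi_n(\theta h)\leq\phi_k(\theta h)\,\phi_k(b^k\theta h)\,\phi_k(b^{n-k}\theta h).
\]
Since $\phi_k'\ll b^k$ and $b^k\lambda\in\Z$, the right-hand side equals
\[
\phi_k\Big(\lambda h_1+\frac{\rho}{q_1}\Big)\,\phi_k\Big(\frac{b^k\rho}{q_1}\Big)\,\phi_k\Big(\frac{\beta h_3}{b^{2k}}+\frac{b^{n-k}\rho}{q_1}\Big)+O(X^{\omega-1/4}).
\]
Given $h_1$, $h'$ and $h_3$, each value of $\rho$ corresponds to one residue class for $h_2$. By orthogonality, this class has probability at most $\Phi/q_1$. We insert this bound, average over $h_1$ and $h_3$ using \eqref{shift}, and sum over $\rho$. This gives
\[
P_n(\theta)\leq\Phi^2q_1^{-1}P_k(\lambda)P_k(\beta b^{-2k})+O(X^{\omega-1/4}),
\]
and \eqref{factor} follows from \eqref{Phi}.

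We now sum the $m$th powers of the three factors in \eqref{factor}. By the choice of $\eta$, for $T\geq1$ we have
\begin{equation}\label{tail1}
\sum_{q_1>T}\sum_{a_1\bmod q_1}q_1^{(2\eta-1)m}\ll T^{-c}.
\end{equation}

For $1\leq j\leq k$, let $\Lambda_j$ be the set of $\lambda\in\R/\Z$ with $b^j\lambda\in\Z$ and $b^{j-1}\lambda\notin\Z$. Their denominators lie between $2^j$ and $b^j$. Lemma \ref{weyl}, with $j$ in place of $n$, therefore gives $P_j(\lambda)\ll b^{-cj}$. By Lemma \ref{trig}(i) and Theorem \ref{mean}, we also have $\sum_{\lambda\in\Lambda_j}P_j(\lambda)^{m_0}\ll b^{\epsilon j}$. Since $P_k\leq P_j$, it follows that
\begin{equation}\label{tail2}
\sum_{\lambda\in\Lambda_j}P_k(\lambda)^m\ll b^{-cj}.
\end{equation}

Finally, suppose that $b^{j-1}<|\beta|\leq b^j$ with $2\leq j\leq k$. By \eqref{top}, we have $P_k(\beta b^{-2k})\leq P_j(\beta b^{-2j})$. Lemma \ref{weyl} applies to the latter with numerator $\pm1$ and denominator $\lfloor b^{2j}/|\beta|\rfloor\in[b^j,b^{j+1}]$. Combining it with Theorem \ref{mean}, we obtain
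\begin{equation}\label{tail3}
\int_{b^{j-1}<|\beta|\leq b^j}P_k(\beta b^{-2k})^m\,d\beta\ll b^{-cj}.
\end{equation}

By \eqref{tail1}--\eqref{tail3}, the complete sums over $a_1/q_1$ and $\lambda$, and the integral over $|\beta|\leq X^\omega$, are each $O(1)$. If $\theta\notin\mathfrak{M}(Q)$, then one of $q_1$, $q_0$ and $|\beta|$ exceeds $Q^{1/2}$, and the corresponding sum or integral is $O(Q^{-c})$. As $\mathfrak{M}(X^\omega)$ has measure $O(X^{3\omega-2})$, we conclude that
\[
\int_{\mathfrak{M}(X^\omega)\setminus\mathfrak{M}(Q)}P_n^m\ll(Q^{-c}+X^{5\omega-1/2})X^{-2}.
\]
With \eqref{minor}, this proves the lemma.
\end{proof}

Taking $Q=1$, and noting that $\mathfrak{M}(1)$ has measure at most $2X^{-2}$, we obtain
\begin{equation}\label{lossless}
\int_0^1P_n^m\ll X^{-2}\qquad(m>2/\alpha).
\end{equation}
This remains true without the coprimality hypothesis. Indeed, if $\Delta=\gcd(A-A)$, then $P_n(\theta)$ is the value at $\Delta^2\theta$ of the corresponding function for the digit set $(A-\min A)/\Delta$.

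We now turn to sums of squares. In case (a), we may write $x=u+v+v'$ with $u,v,v'$ independent and uniform on $\mathcal{A}_n$. By Cauchy's inequality,
\begin{align}
|f(\theta)|^2&\leq\E_{v,v'}\big|\E_u\,e\big(\theta(u+v+v')^2\big)\big|^2\nonumber\\
&\leq\E_{u,u'}\big|\E_{v,v'}\,e\big(2\theta(u-u')(v+v')\big)\big|=P_n(2\theta).\label{casea}
\end{align}

In case (b), we separate the digits according to their position, as in \cite{Green}. Let $\widetilde{\phi}$ and $\widetilde{P}$ be the functions formed from the digit set $A$ in base $b^3$, with $\lfloor n/3\rfloor$ digits. The critical exponent of $\widetilde{P}$ is $6/\alpha$. Write $x=u+bv+b^2v'+x'$, where $u,v,v'$ are uniform on this base $b^3$ set, $x'$ holds the at most two remaining digits, and all four are independent. The same application of Cauchy's inequality gives
\begin{align}
|f(\theta)|^2&\leq\E_{u,u'}\,\widetilde{\phi}\big(2b\theta(u-u')\big)^{1/2}\,\widetilde{\phi}\big(2b^2\theta(u-u')\big)^{1/2}\nonumber\\
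&\leq\tfrac12\widetilde{P}(2b\theta)+\tfrac12\widetilde{P}(2b^2\theta).\label{caseb}
\end{align}

Multiplication by a positive integer $g$ preserves the measure on $\R/\Z$. In both cases, \eqref{moment} therefore follows from \eqref{lossless} with $m=t/2$.

Assume from now on that $\gcd(A-A)=1$. If $g\theta\in\mathfrak{M}(Q)$, then $\theta\in\mathfrak{M}(gQ)$. Replacing $X$ by $b^{3\lfloor n/3\rfloor}$ in \eqref{major} likewise changes $Q$ by at most a bounded factor. Hence Lemma \ref{prune}, together with \eqref{casea} or \eqref{caseb}, gives
\begin{equation}\label{fminor}
\int_{\mathfrak{m}(Q)}|f(\theta)|^t\,d\theta\ll(Q^{-c}+X^{-c})X^{-2}\qquad(t>\kappa).
\end{equation}

It remains to evaluate $f$ on the major arcs of bounded height. For $a/q\equiv\lambda+a_1/q_1$ as above, put
\[
S(a/q)=\E\,e(\lambda\zeta^2)\cdot\frac1{q_1}\sum_{y\bmod q_1}e(a_1y^2/q_1),\qquad V(\beta)=\E\,e(\beta\xi^2).
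\]
For fixed $a/q$ and $\beta$, we claim that
\begin{equation}\label{limit}
f(a/q+\beta X^{-2})\to S(a/q)V(\beta)\qquad(n\to\infty).
\end{equation}
Divide the digits of $x$ into three blocks of nearly equal length. For large $n$, the lowest block determines $e(\lambda x^2)$, and the highest determines $e(\beta x^2/X^2)$ up to $o(1)$. The Fourier transform of $w$ has modulus less than $1$ at each non-zero point of $q_1^{-1}\Z/\Z$, and $(b,q_1)=1$. The contribution of the middle block to $x$ therefore tends to the uniform distribution modulo $q_1$. As the blocks are independent, \eqref{limit} follows.

For fixed $Q$ and large $n$, the arcs of $\mathfrak{M}(Q)$ are disjoint. By \eqref{moment}, \eqref{limit} and dominated convergence,
\[
\sum_{q\leq Q}\sum_{\substack{a\bmod q\\(a,q)=1}}|S(a/q)|^t\int_{-Q}^Q|V(\beta)|^t\,d\beta\ll1\qquad(t>\kappa),
\]
uniformly in $Q$. Since $S(0)=V(0)=1$ and $V$ is continuous, the sum and the integral both converge as $Q\to\infty$. Put
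\begin{align*}
\mathfrak{S}_Q(N)&=\sum_{q\leq Q}\sum_{\substack{a\bmod q\\(a,q)=1}}S(a/q)^se(-aN/q),\\
\mathfrak{J}_Q(y)&=\int_{-Q}^QV(\beta)^se(-\beta y)\,d\beta.
\end{align*}
When $s>\kappa$, these converge absolutely and uniformly as $Q\to\infty$. By Fourier inversion, the limit of $\mathfrak{J}_Q$ is a continuous density $\mathfrak{J}$ for $\xi_1^2+\dots+\xi_s^2$. Similarly, the terms of the series with $q_1=1$ sum to a continuous density $\mathfrak{B}$ for $\zeta_1^2+\dots+\zeta_s^2$. The factorisation of $S(a/q)$ then shows that
\[
\mathfrak{S}_Q(N)\to\mathfrak{B}(N)\prod_{p\nmid b}\sigma_p(N).
\]
By orthogonality, $R_s(N)=\int_0^1f(\theta)^se(-N\theta)\,d\theta$. From \eqref{fminor} and \eqref{limit} we deduce that
\[
\limsup_{n\to\infty}\,\sup_N\big|X^2R_s(N)-\mathfrak{S}_Q(N)\mathfrak{J}_Q(N/X^2)\big|\ll Q^{-c}.
\]
Letting $Q\to\infty$ gives \eqref{asymp}, and completes the proof of Theorem \ref{circle}. \qed

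\medskip

Finally, suppose only that $s>\kappa/2$. The numbers $X^{-2}\mathfrak{S}_Q(N)\mathfrak{J}_Q(N/X^2)$ are the Fourier coefficients of the function equal to $S(a/q)^sV(\beta)^s$ on $\mathfrak{M}(Q)$ and to zero elsewhere. Parseval's identity, \eqref{limit} and \eqref{fminor} with $t=2s$ therefore give
\begin{equation}\label{meansquare}
\limsup_{n\to\infty}X^{-2}\sum_{N\in\Z}\big|X^2R_s(N)-\mathfrak{S}_Q(N)\mathfrak{J}_Q(N/X^2)\big|^2\ll Q^{-c}.
\end{equation}
For consecutive digits, this mean square formula holds throughout the range of Theorem \ref{basic}.

\begin{thebibliography}{99}

\bibitem{Biggs} K. D. Biggs, \emph{Efficient congruencing in ellipsephic sets: the quadratic case}, Acta Arith. \textbf{200} (2021), 331--348.

\bibitem{BB} K. D. Biggs and J. Brandes, \emph{A minimalist version of the circle method and Diophantine problems over thin sets}, preprint (2023).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

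\bibitem{Chang} A. Chang, J. de Dios Pont, R. Greenfeld, A. Jamneshan, Z. K. Li and J. Madrid, \emph{Decoupling for fractal subsets of the parabola}, arXiv:2012.11458.

\bibitem{CDG} F. R. K. Chung, P. Diaconis and R. L. Graham, \emph{Random walks arising in random number generation}, Ann. Probab. \textbf{15} (1987), 1148--1165.

\bibitem{DF} C. Demeter and Y. Fu, \emph{Decoupling for AD-regular sets on the parabola}, arXiv:2605.24109.

\bibitem{EV} S. Eberhard and P. P. Varj\'u, \emph{Mixing time of the Chung--Diaconis--Graham random process}, arXiv:2003.08117.

\bibitem{Green} B. Green, \emph{Waring's problem with restricted digits}, arXiv:2309.09383.

\bibitem{Hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{Shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) \textbf{189} (2019), 319--391.

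\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
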